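# Optimal convergence rates in the Freidlin–Wentzell averaging principle on graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study diffusions on a compact surface with a Hamiltonian drift of size $1/\varepsilon$. By a theorem of Freidlin and Wentzell, the slow component converges weakly to a diffusion on the Reeb graph of the Hamiltonian. We determine the rate of this convergence for every Morse Hamiltonian. The weak error is $O(\varepsilon^{1/2})$, uniformly in time and in the starting point, and the resolvents converge in the energy norm with order $1/4$. Both orders are optimal as soon as the graph branches. The proof pairs the error with solutions of Poisson equations that become singular at the separatrices.

## 1. Introduction

### 1.1. Background

The model problem of this paper is

$$dX^\varepsilon_t=\frac1\varepsilon\nabla^\perp H(X^\varepsilon_t)\,dt+\sqrt2\,dW_t,\qquad X_0^\varepsilon=x,\tag{1.1}$$

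in two dimensions. The process turns quickly along the level curves of $H$ and moves slowly across them. Its slow component is $\pi(X^\varepsilon_t)$, where $\pi$ collapses each connected component of each level set to a point. The image of $\pi$ is a graph $\Gamma$. Freidlin and Wentzell [FW1, FW2] proved that $\pi(X^\varepsilon)$ converges weakly to a diffusion $\bar Y$ on $\Gamma$, with gluing conditions at the vertices that correspond to saddles.

This theorem has been extended to degenerate noise [FWe], to flows on surfaces [DK] and to SPDEs [CF]. It has also been approached through boundary layers [So], viscosity solutions [IS] and Dirichlet forms [BR]. These convergence theorems give no rate.

Rates are well understood when the frozen fast dynamics mixes and depends regularly on the slow variable. Shi, Sun, Wang and Xie [SSWX] obtain strong order $1/2$ and weak order $1$ for monotone coefficients and Lévy noise. See [KM, XZ] for recent long-time results. For Hamiltonian fast motion, Li [Li] gives a rate as long as the process stays near a regular invariant torus. None of these results applies at a saddle level, where the period diverges and the orbits change their topology.

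The closest quantitative work concerns cellular flows. The layer of width $\varepsilon^{1/2}$ around the separatrices goes back to Childress [Ch], and it determines the effective diffusivity [FP, Ko]. Quantitative bounds for steady problems and exit times are proved in [NPR, IKNR]. To our knowledge, no rate was known in the Freidlin–Wentzell theorem for a general Hamiltonian with saddles.

We find the exact order. For every Morse Hamiltonian on a compact surface and every sufficiently regular $F$ on $\Gamma$,

$$\sup_{t\ge0}\sup_x\big|\mathbb E_xF(\pi(X^\varepsilon_t))-\mathbb E_{\pi(x)}F(\bar Y_t)\big|\le C\varepsilon^{1/2}.\tag{1.2}$$

There is no logarithmic loss, the starting point may lie on a separatrix, and several saddles may share a level. If $\Gamma$ branches, a matching lower bound holds. Branching therefore lowers the usual weak order from $1$ to $1/2$.

### 1.2. Main techniques for the proofs

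We follow the scheme of [SSWX]. An energy identity reduces the error to its pairing with a centred term. That term is written as the fast generator applied to the solution of a Poisson equation, and this solution is allowed to be unbounded.

*Techniques for strong convergence.* We compare resolvents. The centred term now has two parts: a function $q$, and a measure carried by the separatrices. For $q$ we solve the Poisson equation along each closed orbit. The gradient of the solution blows up at critical levels, but slowly enough that this part is of lower order.

The measure produces the main error. We move its $n$-th Fourier mode a distance $(\varepsilon/|n|)^{1/2}$ off the separatrix and solve the Poisson equation there. This gives an $L^4$ inequality on the separatrices with a gain of $\varepsilon^{1/4}$ (Proposition 4.2).

*Techniques for weak convergence.* A truncation argument carried out on the separatrices turns this inequality into a uniform bound of order $\varepsilon^{1/2}$. The Kolmogorov equation on $\Gamma$ then gives (1.2).

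Several tools are classical. The coordinates in the layer are a variant of those in [Ch, FP, NPR]. The truncation method is Stampacchia's [KS], and its insensitivity to incompressible drifts is known; see [BKNR]. We also use a duality argument of Aubin–Nitsche type and the identity behind the Trotter–Kato theorem.

### 1.3. Organization

Section 2 contains the assumptions, the results and two examples. Section 3 collects estimates for the resolvent, the frozen flow and the averaged equation. Section 4 treats the Poisson equations, and Section 5 proves the theorems. The appendix constructs the coordinates near a separatrix.

The constants $c,C>0$ may change between lines and never depend on $\varepsilon\in(0,1]$.

## 2. Main results

### 2.1. Notations and assumptions

**A1 (Phase space).** $M$ is a compact, connected, oriented smooth surface, possibly with boundary. It carries a smooth area form $dx$ and a smooth Riemannian metric.

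**A2 (Hamiltonian).** $H\in C^\infty(M)$ has only nondegenerate critical points. None lies on $\partial M$, and $H$ is constant on each component of $\partial M$.

Gradients and lengths refer to the metric, the divergence refers to $dx$, and $\Delta=\operatorname{div}\nabla$. In a planar domain this covers every operator $\sum\partial_i(\mathsf a_{ij}\partial_j)$ with a smooth, symmetric, positive definite matrix $\mathsf a$.

Vector fields act on functions as derivatives. The Hamiltonian field $v$ is defined by $(v\phi)\,dx=dH\wedge d\phi$. It is divergence free, orthogonal to $\nabla H$ and tangent to $\partial M$, and $|v|\asymp|\nabla H|$. Let $X^\varepsilon$ be the normally reflected diffusion with generator

$$\mathscr L^\varepsilon=\Delta+\varepsilon^{-1}v,$$

and let $P^\varepsilon_t$ be its semigroup.

*The graph.* Let $S$ be the union of $\partial M$ and of the components of level sets that contain a critical point. A component of $S$ is an extremum, a boundary circle, or a *saddle network*. A network is a connected finite union of saddles and of orbits joining them, which we call *arcs*. We denote the networks by $S_1,\dots,S_m$ and their union by $\Sigma$.

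Each component $U_e$ of $M\setminus S$ is an open cylinder filled by periodic orbits $\gamma_e(h)\subset\{H=h\}$, where $h$ ranges over an interval $I_e$. The intervals $I_e$ are the edges of $\Gamma$, and the components of $S$ are its vertices. We identify a function $F$ on $\Gamma$ with $F\circ\pi$. A prime denotes $d/dh$ along an edge.

Write $\oint\phi$ for the time integral of $\phi$ over one period of $\gamma_e(h)$, so that $\int_{U_e}\phi\,dx=\int_{I_e}(\oint\phi)\,dh$. Put

$$T=\oint1,\qquad \alpha=\oint|\nabla H|^2,\qquad \bar\phi=T^{-1}\oint\phi .$$

On the arcs we use the finite measure $d\mu=|\nabla H|^2dt$, where $t$ is the time of the flow of $v$. It is comparable to $|\nabla H|$ times arc length.

*The averaged equation.* On $W^{1,2}(M)$ define

$$a(u,\phi)=\int_M(u\phi+\nabla u\cdot\nabla\phi)\,dx,\qquad B_\varepsilon(u,\phi)=a(u,\phi)-\frac1\varepsilon\int_M(vu)\phi\,dx,$$

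and $\|u\|_{1,2}^2=a(u,u)$. Let $\mathcal V=\{F\in W^{1,2}(M):vF=0\}$. Its elements are functions on $\Gamma$ that are continuous at the saddle vertices.

The restriction of $a$ to $\mathcal V$ defines a self-adjoint operator $A=1-\bar{\mathscr L}$ on the $L^2$ closure of $\mathcal V$. Explicitly,

$$\bar{\mathscr L}F=T^{-1}(\alpha F')'\ \text{ on the edges},\qquad \sum_{e\sim O}\pm(\alpha F')_e(O)=0\ \text{ at each vertex }O,$$

where the sign is $+$ if $H$ increases from $O$ into $e$. This is the generator of the Freidlin–Wentzell diffusion $\bar Y$; compare [BR]. We write $\bar P_t$ for its semigroup.

For a continuous linear functional $\sigma$ on $W^{1,2}(M)$, the Lax–Milgram lemma defines $R^\varepsilon\sigma\in W^{1,2}(M)$ and $\bar R\sigma\in\mathcal V$ by

$$B_\varepsilon(R^\varepsilon\sigma,\phi)=\sigma(\phi)\quad(\phi\in W^{1,2}(M)),\qquad a(\bar R\sigma,F)=\sigma(F)\quad(F\in\mathcal V).$$

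For a bounded function $f$ these are the resolvents

$$R^\varepsilon f(x)=\mathbb E_x\int_0^\infty e^{-t}f(X_t^\varepsilon)\,dt,\qquad \bar Rf(x)=\mathbb E_{\pi(x)}\int_0^\infty e^{-t}\bar f(\bar Y_t)\,dt .$$

*Observables.* On $U_e$ put

$$\rho=\operatorname{dist}(H,\partial I_e),\qquad \Lambda=\log(2+1/\rho),\qquad N=\nabla H/|\nabla H|^2 .$$

Let $\mathcal B$ be the space of $f\in C^1(M\setminus S)$ with $\|f\|_*:=\sup(|f|+\rho|Nf|)<\infty$. By Lemma 3.2 below, $C^1(M)\subset\mathcal B$.

### 2.2. Main results

**Theorem 2.1 (Strong convergence of resolvents).** Assume A1 and A2. There is $C$ such that, for all $f\in\mathcal B$ and $\varepsilon\in(0,1]$,

$$\|R^\varepsilon f-\bar Rf\|_{1,2}\le C\varepsilon^{1/4}\|f\|_*,\qquad \sup_M|R^\varepsilon f-\bar Rf|\le C\varepsilon^{1/2}\|f\|_* .$$

**Theorem 2.2 (Weak convergence).** Assume A1 and A2. There is $C$ such that, for all $F\in D(A^3)$ and $\varepsilon\in(0,1]$,

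$$\sup_{t\ge0}\sup_{x\in M}\big|\mathbb E_xF(\pi(X^\varepsilon_t))-\mathbb E_{\pi(x)}F(\bar Y_t)\big|\le C\varepsilon^{1/2}\|A^3F\|_2 .$$

**Remark 2.3.** The domain $D(A^3)$ contains every function that is smooth on the edges and constant near each vertex. Also, the adjoint of $P_t^\varepsilon$ is the semigroup associated with $-H$, which has the same averaged process. Hence, if $X_0^\varepsilon$ has density $F\in D(A^3)$, the density of $X^\varepsilon_t$ differs from $\bar P_tF$ by at most $C\varepsilon^{1/2}\|A^3F\|_2$, uniformly in space and time.

We say that $\bar Rf$ has a *kink* if, at some saddle vertex, its one-sided derivatives along the adjacent edges are not all equal.

**Theorem 2.4 (Optimality).** Assume A1 and A2.

(i) Let $f\in\mathcal B$. If $\bar Rf$ has a kink, there is $c>0$ such that, for all small $\varepsilon$,

$$\|R^\varepsilon f-\bar Rf\|_{1,2}\ge c\varepsilon^{1/4},\qquad \|R^\varepsilon f-\bar Rf\|_{L^1}\ge c\varepsilon^{1/2}.$$

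If it has no kink, both errors in Theorem 2.1 are $O(\varepsilon^\beta)$ for every $\beta<2/3$.

(ii) If $\Gamma$ has a vertex of degree at least three, there are $F\in\bigcap_kD(A^k)$ and $t_0,c>0$ such that $\sup_{t\le t_0}\|P^\varepsilon_tF-\bar P_tF\|_\infty\ge c\varepsilon^{1/2}$ for all small $\varepsilon$.

**Remark 2.5.** The theorems also hold for the process killed at $\partial M$. In particular, they apply to the planar equation (1.1) up to its exit from a bounded regular sublevel set. One replaces $W^{1,2}$ by $W^{1,2}_0$, which is preserved by all the truncations below. The boundary term in Proposition 3.5 then vanishes because the test function does, and no mean has to be subtracted in Section 5.2.

We do not treat noncompact surfaces, degenerate critical points, or perturbations that fail to preserve $dx$. The exponent $2/3$ is not claimed to be optimal.

### 2.3. Examples

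Both examples use the Euclidean metric and Lebesgue measure.

**Example 2.6 (Double well).** Let $H=\frac12x_2^2+\frac14(x_1^2-1)^2$ on $M=\{H\le1\}$, and let $f=x_1$. The graph has one vertex of degree three.

**Example 2.7 (Cellular flow).** Let $H=\sin x_1\sin x_2$ on $(\mathbb R/2\pi\mathbb Z)^2$, and let $f=\sin x_1$. The four saddles form one network, and $\Gamma$ is a star with four edges.

In each case a symmetry preserves $H$ and changes the sign of $f$: it is $x\mapsto-x$ in the first case and $x\mapsto x+(\pi,\pi)$ in the second. Hence $\bar u=\bar Rf$ vanishes at the saddle vertex $O$.

Take an edge on which $\bar f>0$. Let $G\ge0$ solve $(\alpha G')'=TG$ there, with $G(O)=1$ and zero flux at the extremum. Green's formula gives $|(\alpha\bar u')(O)|=\int T\bar fG\,dh>0$. The mirror edge has the opposite slope, so $\bar u$ has a kink. The resolvent error is therefore of exact order $\varepsilon^{1/2}$ in every $L^p$, $1\le p\le\infty$.

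## 3. Preliminaries

Assumptions A1 and A2 are in force from now on.

### 3.1. A priori estimates

Since $v$ is skew-symmetric, for $u,\phi\in W^{1,2}(M)$ and $F\in\mathcal V$ we have

$$\begin{gathered}B_\varepsilon(u,u)=\|u\|_{1,2}^2,\qquad B_\varepsilon(u,u_+)=\|u_+\|_{1,2}^2,\\ B_\varepsilon(u,F)=B_\varepsilon(F,u)=a(u,F),\qquad B_\varepsilon(u,\phi)=B_{-\varepsilon}(\phi,u).\end{gathered}\tag{3.1}$$

Changing the sign of $\varepsilon$ amounts to replacing $H$ by $-H$, so our estimates also apply to $R^{-\varepsilon}$.

We use Stampacchia's lemma [KS, Chapter II, Lemma B.1]. It states that if $\mathfrak m\ge0$ is nonincreasing and

$$\mathfrak m(l)\le\Big(\frac{D}{l-k}\Big)^s\mathfrak m(k)^\nu\qquad(l>k\ge k_0)$$

with $s>0$ and $\nu>1$, then $\mathfrak m(k_0+D')=0$ for $D'=2^{\nu/(\nu-1)}D\,\mathfrak m(k_0)^{(\nu-1)/s}$.

**Lemma 3.1.** Let $r>1$ and $p>2$. If $B_\varepsilon(y,\phi)=\int(g\phi+G\cdot\nabla\phi)\,dx$ for all $\phi\in W^{1,2}(M)$, then

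$$\|y\|_{1,2}+\|y\|_\infty\le C_{r,p}(\|g\|_r+\|G\|_p).$$

*Proof.* Let $K=\|g\|_r+\|G\|_p$. For $k\ge0$ put $y_k=(y-k)_+$ and $\mathfrak m(k)=|\{y>k\}|$. By (3.1), $\|y_k\|_{1,2}^2\le B_\varepsilon(y,y_k)$. Hölder's inequality and the embeddings $W^{1,2}\subset L^s$, $s<\infty$, give

$$\|y_k\|_{1,2}\le CK\,\mathfrak m(k)^\eta$$

for some $\eta\in(0,1)$ depending on $r$ and $p$. With $s=2/\eta$ it follows that $\mathfrak m(l)\le(CK/(l-k))^s\mathfrak m(k)^2$, so $y\le CK$. The same argument applies to $-y$, and the case $k=0$ gives the energy bound. ∎

### 3.2. The frozen equation

The frozen dynamics is the flow $\varphi_t$ of $v$.

**Lemma 3.2.** The following statements hold on $M\setminus S$.

(a) We have $|\nabla H|^2\ge c\rho$, $T\le C\Lambda$, $\alpha\ge c\rho$ and $|\nabla H|^2\le C\alpha$. Near an extremum $T\le C$. At every other end of an edge, $\alpha$ has a finite positive limit.

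(b) We have $(\oint\phi)'=\oint\operatorname{div}(\phi N)$ and $|\operatorname{div}N|\le C/\rho$.

(c) We have $|\alpha'|\le C\Lambda$, $|T'|+|\alpha''|\le C\Lambda/\rho$ and $|\bar f'|\le C\|f\|_*/\rho$.

(d) We have $vN-Nv=(\operatorname{div}N)\,v$.

*Proof.* (a) Only neighbourhoods of critical points need attention, and there we use Morse charts. Near an extremum, $|\nabla H|^2\asymp\rho$ and $v$ is a nonvanishing multiple of the rotation field. Thus $T\asymp1$ and $\alpha\asymp\rho$.

Near a saddle $z$ we may write $H-H(z)=x_1x_2$, and $v$ is a nonvanishing multiple of $x_1\partial_1-x_2\partial_2$. Hence $|\nabla H|^2\ge c|x_1x_2|\ge c\rho$, and an orbit crosses the chart in time at most $C\Lambda$. As $h$ tends to a saddle end of $I_e$, the measures $|\nabla H|^2dt$ on $\gamma_e(h)$ converge weakly to $\mu$ restricted to the arcs bounding that end. Indeed, this is clear away from the saddles, and the mass within distance $\eta$ of a saddle is $O(\eta^2)$.

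(b) Apply the divergence theorem between two orbits and use $NH=1$. The bound follows from $|\operatorname{div}N|\le C|\nabla H|^{-2}$.

(c) By (b),

$$\alpha'=\oint\Delta H,\quad \alpha''=\oint\operatorname{div}(\Delta H\,N),\quad T'=\oint\operatorname{div}N,\quad T\bar f'=\oint\big(Nf+(f-\bar f)\operatorname{div}N\big).$$

The estimates follow from (a) and (b).

(d) Take the Lie derivative along $N$ of $\iota_vdx=-dH$. Since $NH=1$, the result is $\iota_{[N,v]}dx+(\operatorname{div}N)\,\iota_vdx=0$. ∎

Suppose that an edge $e$ ends at a network on the level $H=c_0$. The corresponding *collar* is $U=\{x\in U_e:0<|H-c_0|<h_0\}$, where $h_0$ is small and fixed. On a collar we write $h=|H-c_0|$.

Each arc bounds exactly one collar from above and one from below. Any two collars of a network are joined by a chain in which consecutive collars share an arc. This holds because the four sectors at a saddle are linked cyclically by arcs and the network is connected.

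**Lemma 3.3.** On each collar there is an angle $\theta$ such that $(h,\theta)$ is a diffeomorphism onto $Q=(0,h_0)\times\mathbb R/2\pi\mathbb Z$. It extends smoothly to the bounding arcs and maps them onto $\{h=0\}$ minus finitely many points. Moreover,

$$\int_U|\nabla w|^2dx\asymp\int_Q\big(|\partial_hw|^2+|\partial_\theta w|^2\big)\,dh\,d\theta,\qquad \int_U(vw)\phi\,dx=\pm\int_Q(\partial_\theta w)\phi\,dh\,d\theta .$$

Finally, $dh\,d\theta\le C\,dx$ in $U$, and $d\theta\asymp d\mu$ on the bounding arcs.

The proof is in the appendix.

### 3.3. The averaged equation

**Lemma 3.4.** Let $G=\bar R(g\,dx+\kappa_0\mu)$, with $g\in L^2(M)$ and $\kappa_0\in L^\infty(\mu)$. Then

$$\|G\|_*\le C(\|g\|_2+\|\kappa_0\|_\infty),\qquad \sup|G'|\le C(\|g\|_\infty+\|\kappa_0\|_\infty).$$

The flux $J=\alpha G'$ has a limit at each end of each edge, and this limit is zero at extrema and boundary circles.

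*Proof.* Let $K=\|g\|_2+\|\kappa_0\|_\infty$. The trace theorem gives $\|G\|_{1,2}\le CK$. Test functions supported inside an edge give $J'=T(G-\bar g)$. Thus $J$ is absolutely continuous, with total variation at most $CK$. Since also $\int J^2/\alpha\,dh\le CK^2$, we get $|J|\le CK$.

A test function equal to $1$ near an extremum or a boundary circle shows that $J$ vanishes there. Near an extremum, the Cauchy–Schwarz inequality now gives $|J|\le CK\rho^{1/2}$, so $|G'|\le CK\rho^{-1/2}$. Away from the extrema, $|G'|\le CK$. This proves the first estimate.

If $g$ is bounded, then $|J|\le C\rho(K+\|g\|_\infty)$ near an extremum, which gives the second. ∎

The next proposition identifies the centred term.

**Proposition 3.5.** Let $\sigma=f\,dx+\kappa_0\mu$ with $\|f\|_*+\|\kappa_0\|_\infty\le1$, and let $\bar u=\bar R\sigma$. Then

$$\sigma(\phi)-a(\bar u,\phi)=\int_Mq\phi\,dx+\int_\Sigma\kappa\phi\,d\mu\qquad(\phi\in W^{1,2}(M)),\tag{3.2}$$

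where $q\in C^1(M\setminus S)$ and

$$\bar q=0,\qquad |q|\le C\Lambda,\qquad |Nq|\le C\Lambda^2/\rho,\tag{3.3}$$

$$|\kappa|\le C,\qquad \int_{S_j}\kappa\,d\mu=0\quad(1\le j\le m).\tag{3.4}$$

On each arc, $\kappa=\kappa_0+p_+-p_-$, where $p_\pm$ are the limits of $\bar u'$ from above and from below.

*Proof.* Put $q=f-\bar u+\Delta\bar u$ on $M\setminus S$. With $k=\bar u-\bar f$ and $\omega=|\nabla H|^2/\alpha$, the equation $(\alpha\bar u')'=Tk$ gives

$$q=f-\bar u+\omega\,(Tk-\alpha'\bar u')+\bar u'\Delta H .$$

The function $N|\nabla H|^2$ is bounded. Lemmas 3.2 and 3.4 therefore yield

$$|k|+|\bar u'|+\omega\le C,\qquad |k'|+|N\Delta H|\le C/\rho,\qquad |\bar u''|+|N\omega|\le C\Lambda/\rho .$$

The two bounds in (3.3) follow. In particular, $q\in L^2(M)$.

For smooth $\phi$, integrate by parts on $U_e\cap\{\rho>\eta\}$. The boundary terms in $-\int\nabla\bar u\cdot\nabla\phi\,dx$ are $\pm\bar u'\oint\phi|\nabla H|^2$, with the sign $+$ at the lower end of $I_e$. As $\eta\to0$, they vanish at extrema and boundary circles, because the flux does. At the networks they add up to $\int(p_+-p_-)\phi\,d\mu$. This proves (3.2) for smooth $\phi$, and the general case follows by density.

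The left side of (3.2) vanishes on $\mathcal V$. Test functions supported in an edge give $\bar q=0$. A function in $\mathcal V$ equal to $1$ on $S_j$ and to $0$ on the other networks then gives the zero mean in (3.4). ∎

## 4. Poisson equations with singular coefficients

We first treat the function $q$.

**Proposition 4.1.** Let $q$ satisfy (3.3), and define

$$\Phi(x)=\frac1T\int_0^Tt\,q(\varphi_t(x))\,dt,\qquad x\in M\setminus S .$$

Then $v\Phi=q$, $|\Phi|\le C\Lambda^2$ and $|\nabla\Phi|\le C\Lambda^3/\rho$. Moreover, for each $\beta<2/3$,

$$\|R^{\pm\varepsilon}q\|_{1,2}+\|R^{\pm\varepsilon}q\|_\infty\le C_\beta\,\varepsilon^\beta.\tag{4.1}$$

*Proof.* **Step 1: regularity.** The function $\Phi$ is $C^1$ on $M\setminus S$. Integration by parts in $t$ gives $v\Phi=q-\bar q=q$. Also $\bar\Phi=0$ and $|\Phi|\le C\Lambda^2$.

By Lemma 3.2(d), $v(N\Phi)=\operatorname{div}(qN)$ in the sense of distributions. The right side is continuous and bounded by $C\Lambda^2/\rho$. So the oscillation of $N\Phi$ on an orbit is at most $C\Lambda^3/\rho$.

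Differentiating $\oint\Phi=0$ gives $\oint N\Phi=-\oint\Phi\operatorname{div}N$. Hence the average of $N\Phi$ on an orbit is bounded by $C\Lambda^2/\rho$. Therefore

$$|\nabla\Phi|\le|\nabla H|\,|N\Phi|+|q|/|v|\le C\Lambda^3/\rho .$$

**Step 2: the corrected error.** Let $\chi=\min\{1,(\rho/\delta-1)_+\}$ and $\Phi_\delta=\chi\Phi$. Since $v\chi=0$, we have $v\Phi_\delta=\chi q$. Thus $y=R^\varepsilon q+\varepsilon\Phi_\delta$ satisfies

$$B_\varepsilon(y,\phi)=\int(1-\chi)q\phi\,dx+\varepsilon\,a(\Phi_\delta,\phi).$$

Put $L=\log(2+1/\delta)$. Using $T\le C\Lambda$ to integrate over the level curves, we obtain

$$\|(1-\chi)q\|_r\le C\delta^{1/r}L^2,\qquad \|\nabla\Phi_\delta\|_p\le C\delta^{1/p-1}L^4,\qquad \|\Phi_\delta\|_\infty\le CL^2 .$$

Take $\delta=\varepsilon^{2/3}$ and apply Lemma 3.1. Up to logarithms, $R^\varepsilon q$ is bounded in both norms by $\varepsilon^{2/(3r)}+\varepsilon^{1/3+2/(3p)}$. Choosing $r$ close to $1$ and $p$ close to $2$ proves (4.1). ∎

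We turn to the separatrices. Call $w\in W^{1,2}(M)$ *$\varepsilon$-harmonic* if $B_\varepsilon(w,\phi)=0$ for every $\phi\in W^{1,2}(M)$ with zero trace on $\Sigma$. For such $w$, the number $B_\varepsilon(w,\phi)$ depends only on the trace of $\phi$. Let $\langle w\rangle_j$ be the $\mu$-average of $w$ on $S_j$.

**Proposition 4.2.** Every $\varepsilon$-harmonic function $w$ satisfies

$$\|w-\langle w\rangle_j\|_{L^4(S_j,\mu)}\le C\varepsilon^{1/4}\|w\|_{1,2},\qquad 1\le j\le m.\tag{4.2}$$

*Proof.* Put $K=\|w\|_{1,2}$ and work first in one collar, in the coordinates of Lemma 3.3. For $\Phi\in C_c^\infty(Q)$, harmonicity gives

$$\Big|\int_Qw\,\partial_\theta\Phi\,dh\,d\theta\Big|=\varepsilon|a(w,\Phi)|\le C\varepsilon K\|\nabla_{h,\theta}\Phi\|_{L^2(Q)} .\tag{4.3}$$

The last step uses the Poincaré inequality on $M$ for functions that vanish outside the collar.

Write $w=\sum_nw_n(h)e^{in\theta}$ and $a_n^2=\int_0^{h_0}(|w_n'|^2+n^2|w_n|^2)\,dh$. Then $\sum a_n^2\le CK^2$. Fix a nonnegative $\zeta\in C_c^\infty(0,h_0)$ with integral one. For $n\ne0$ set

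$$\delta_n=\min\{(\varepsilon/|n|)^{1/2},\,1/|n|\},\qquad \zeta_n(h)=\delta_n^{-1}\zeta(h/\delta_n),\qquad b_n=\int w_n\zeta_n\,dh .$$

By the Cauchy–Schwarz inequality,

$$|w_n(0)-b_n|^2\le C\delta_na_n^2 .\tag{4.4}$$

If $|n|>1/\varepsilon$, then $\delta_n=1/|n|$ and

$$|b_n|^2\le C\delta_n^{-1}\|w_n\|_2^2\le C\delta_na_n^2 .\tag{4.5}$$

For the remaining modes, put $D=\sum_{0<|n|\le1/\varepsilon}\delta_n^{-1}|b_n|^2$. The Poisson equation

$$\partial_\theta\Phi=\sum_{0<|n|\le1/\varepsilon}\delta_n^{-1}b_n\zeta_n(h)e^{in\theta}$$

has the real solution $\Phi\in C_c^\infty(Q)$ obtained by dividing the $n$-th term by $in$. For this solution, $\int_Qw\,\partial_\theta\Phi=2\pi D$. In this range $|n|\delta_n\le1$ and $n^2\delta_n^4=\varepsilon^2$, so

$$\|\nabla_{h,\theta}\Phi\|_{L^2(Q)}^2\le C\sum_{0<|n|\le1/\varepsilon}\frac{|b_n|^2}{n^2\delta_n^2}\big(\delta_n^{-3}+n^2\delta_n^{-1}\big)\le C\varepsilon^{-2}D .$$

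Thus (4.3) gives $D\le CK^2$. Together with (4.4), (4.5) and $\delta_n^{-1}\ge(|n|/\varepsilon)^{1/2}$, this yields

$$\sum_{n\ne0}|n|^{1/2}|w_n(0)|^2\le C\varepsilon^{1/2}K^2 .$$

On the circle, $W^{1/4,2}$ embeds in $L^4$. Hence, on the arcs bounding the collar, $w$ is within $C\varepsilon^{1/4}K$ of a constant in $L^4(\mu)$.

Every arc has positive $\mu$-measure. So the constants of two collars that share an arc differ by at most $C\varepsilon^{1/4}K$. Since all collars of $S_j$ are joined by chains, (4.2) follows. ∎

## 5. Proofs of main results

### 5.1. Proof of Theorem 2.1

By homogeneity we may assume $\|f\|_*\le1$. Let $\bar u=\bar Rf$ and $Z=R^\varepsilon f-\bar u$. By (3.1) and Proposition 3.5,

$$Z=R^\varepsilon q+w,\qquad w:=R^\varepsilon(\kappa\mu).\tag{5.1}$$

The first term is controlled by (4.1). It remains to prove

$$\|w\|_{1,2}\le C\varepsilon^{1/4},\qquad \|w\|_\infty\le C\varepsilon^{1/2}.\tag{5.2}$$

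The function $w$ is $\varepsilon$-harmonic, and it vanishes if there are no saddles.

**Step 1: energy.** By (3.4) and (4.2),

$$\|w\|_{1,2}^2=B_\varepsilon(w,w)=\sum_j\int_{S_j}\kappa\,(w-\langle w\rangle_j)\,d\mu\le C\varepsilon^{1/4}\|w\|_{1,2}.$$

This is the first bound in (5.2). A second application of (4.2) gives

$$\|w-\langle w\rangle_j\|_{L^4(S_j,\mu)}\le C\varepsilon^{1/2}.\tag{5.3}$$

**Step 2: the averages.** Fix $j$ and let $G=\bar R(1_{S_j}\mu)$. Let $q^*,\kappa^*$ be the functions that Proposition 3.5 associates with this source. Since $G$ is constant on each network,

$$a(G,w)=B_\varepsilon(w,G)=\int\kappa G\,d\mu=0 .$$

Taking $\phi=w$ in (3.2) therefore gives

$$\int_{S_j}w\,d\mu=\int_Mq^*w\,dx+\int_\Sigma\kappa^*w\,d\mu .$$

The last integral is $O(\varepsilon^{1/2})$ by (5.3), because $\kappa^*$ has zero mean on each network. For the first integral on the right, put $z=R^{-\varepsilon}q^*$. Then (3.1), the trace theorem and (4.1) give

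$$\Big|\int_M q^*w\,dx\Big|=|B_{-\varepsilon}(z,w)|=|B_\varepsilon(w,z)|=\Big|\int_\Sigma\kappa z\,d\mu\Big|\le C\|z\|_{1,2}\le C\varepsilon^{1/2}.$$

Combining this with (5.3), we obtain

$$\|w\|_{L^4(\mu)}\le C\varepsilon^{1/2}.\tag{5.4}$$

**Step 3: truncation on the separatrices.** The function $(w-k)_+$ need not be $\varepsilon$-harmonic, so (4.2) cannot be applied to it. For $k\ge0$, let $w_k$ instead be the $\varepsilon$-harmonic function with trace $(w-k)_+$ on $\Sigma$. It exists by the Lax–Milgram lemma.

Put $\psi=2(w-k)-w_k$. On $\Sigma$, this function equals $w-k$ where $w>k$, and it is nonpositive elsewhere. So $\psi_+$ and $w_k$ have the same trace, and $B_\varepsilon(w_k,\psi_+)=\|w_k\|_{1,2}^2$. By (3.1),

$$0\le B_\varepsilon(\psi,\psi_+)=2\int_\Sigma\kappa\,(w-k)_+\,d\mu-2k\int_M\psi_+\,dx-\|w_k\|_{1,2}^2 .$$

With $\mathfrak m(k)=\mu(\{w>k\})$, it follows that

$$\|w_k\|_{1,2}^2\le C\|w_k\|_{L^1(\mu)}\le C\,\mathfrak m(k)^{3/4}\|w_k\|_{L^4(\mu)} .\tag{5.5}$$

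On the other hand, (4.2) applied to $w_k$ gives

$$\|w_k\|_{L^4(\mu)}\le C\varepsilon^{1/4}\|w_k\|_{1,2}+C_1\mathfrak m(k)^{3/4}\|w_k\|_{L^4(\mu)} .$$

By (5.4) and Chebyshev's inequality, there is $k_0=C\varepsilon^{1/2}$ with $C_1\mathfrak m(k_0)^{3/4}\le1/2$. For $k\ge k_0$ we absorb the last term and use (5.5), which gives

$$\|w_k\|_{L^4(\mu)}\le C\varepsilon^{1/2}\mathfrak m(k)^{3/4}.$$

Consequently,

$$\mathfrak m(l)\le\Big(\frac{C\varepsilon^{1/2}}{l-k}\Big)^4\mathfrak m(k)^3\qquad(l>k\ge k_0).$$

Stampacchia's lemma shows that $w\le k_1:=C\varepsilon^{1/2}$ almost everywhere on $\Sigma$.

The function $(w-k_1)_+$ now has zero trace, so

$$\|(w-k_1)_+\|_{1,2}^2\le B_\varepsilon\big(w,(w-k_1)_+\big)=0 .$$

Hence $w\le k_1$ almost everywhere on $M$. The same argument applies to $-w$, and (5.2) follows. Both resolvents are continuous, so the resulting bound on $Z$ holds at every point. ∎

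### 5.2. Proof of Theorem 2.2

Put $E=R^\varepsilon-\bar R$. If $G\in D(A)$, then $G=\bar R(AG)$. Lemma 3.4 and Theorem 2.1 therefore give

$$\|EG\|_\infty\le C\varepsilon^{1/2}\|AG\|_2 .\tag{5.6}$$

Both semigroups preserve constants, so we may assume $\int F\,dx=0$. Let $U_s=\bar P_sF$ be the solution of the Kolmogorov equation $\partial_sU_s=\bar{\mathscr L}U_s$. The Poincaré inequality on $M$ gives a spectral gap $\gamma>0$ for $\bar{\mathscr L}$. Hence

$$\|A^3U_s\|_2\le e^{-\gamma s}\|A^3F\|_2 .$$

Define the corrected solution $V_s=R^\varepsilon AU_s=U_s+EAU_s$. It satisfies

$$\mathscr L^\varepsilon V_s=V_s-AU_s,\qquad \partial_sV_s=V_s-R^\varepsilon A^2U_s .$$

Thus $(\partial_s-\mathscr L^\varepsilon)V_s=-EA^2U_s$. Duhamel's formula in $L^2(M)$ yields

$$P^\varepsilon_tF-\bar P_tF=EAU_t-P^\varepsilon_tEAF+\int_0^tP^\varepsilon_{t-s}EA^2U_s\,ds .$$

The semigroup $P_t^\varepsilon$ is a contraction on $L^\infty$, and $A\ge1$. By (5.6), the right side is bounded by

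$$C\varepsilon^{1/2}\Big(2+\int_0^\infty e^{-\gamma s}ds\Big)\|A^3F\|_2 .$$

The left side is continuous in $x$, so the bound holds for every starting point. ∎

### 5.3. Proof of Theorem 2.4

(i) We keep the notation (5.1). If there is no kink, then $\kappa=0$, and the claim follows from (4.1).

Suppose there is a kink at $S_j$. Since the collars are joined by chains, $\kappa$ is a nonzero constant on some arc of $S_j$. Near a point of this arc choose flow-box coordinates $(h,s)$ in which the arc is $\{h=0\}$, $v=\partial_s$ and $dx=dh\,ds$. For small $\delta$, let

$$\phi=\xi(s)\chi(h/\delta),$$

where $\xi\ge0$ is a nonzero bump function and $\chi\in C_c^\infty(-1,1)$ satisfies $\chi(0)=1$. The number $c_1=|\int\kappa\phi\,d\mu|$ is positive and independent of $\delta$. Since $\int v\phi\,dx=0$,

$$c_1=|B_\varepsilon(w,\phi)|\le|a(w,\phi)|+\frac1\varepsilon\Big|\int(w-\langle w\rangle_j)\,\xi'(s)\chi(h/\delta)\,dh\,ds\Big| .$$

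We have $\|\phi\|_{1,2}\le C\delta^{-1/2}$. For $|h|\le\delta$ we also have $|w(h,s)-w(0,s)|\le\delta^{1/2}\|\partial_hw(\cdot,s)\|_2$. Together with (4.2), these bounds give

$$c_1\le C\Big(\delta^{-1/2}+\frac\delta\varepsilon\big(\varepsilon^{1/4}+\delta^{1/2}\big)\Big)\|w\|_{1,2}.$$

The choice $\delta=\varepsilon^{1/2}$ shows that $\|w\|_{1,2}\ge c\varepsilon^{1/4}$. By (4.1), the same lower bound holds for $Z$ when $\varepsilon$ is small.

For the $L^1$ bound, recall that $B_\varepsilon(Z,\phi)=\int f\phi\,dx-a(\bar u,\phi)$. Taking $\phi=\bar u$ gives $a(Z,\bar u)=0$. Taking $\phi=Z$ then gives

$$\|Z\|_{1,2}^2=\int_M fZ\,dx\le\|f\|_\infty\|Z\|_{L^1},$$

which completes the proof of (i).

(ii) Let $O$ be a vertex of degree at least three. The solutions $(p_e)$ of $\sum_{e\sim O}\pm\alpha_e(O)p_e=0$ form a space of dimension at least two. Choose one whose entries are not all equal.

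Define $\bar u$ near $O$ by $\bar u(O)=0$ and $\alpha\bar u'=\alpha_e(O)p_e$ on the edge $e$, and cut it off smoothly farther from $O$. Then $\bar{\mathscr L}\bar u$ is smooth and vanishes near every vertex. Hence $F=A\bar u$ belongs to $\bigcap_kD(A^k)$, and $\bar RF=\bar u$ has a kink.

By (i) and Theorem 2.2, for any $t_0>0$ and all small $\varepsilon$,

$$c\varepsilon^{1/2}\le\int_0^\infty e^{-t}\|P_t^\varepsilon F-\bar P_tF\|_\infty\,dt\le\sup_{t\le t_0}\|P_t^\varepsilon F-\bar P_tF\|_\infty+Ce^{-t_0}\varepsilon^{1/2}.$$

It suffices to choose $t_0$ with $Ce^{-t_0}\le c/2$. ∎

## 6. Appendix: proof of Lemma 3.3

Around each saddle of the network choose a Morse chart with $H-c_0=x_1x_2$. Choose an auxiliary metric on $M$ that is Euclidean in these charts, and let $\tilde\nabla$ and $d\tilde\ell$ be its gradient and length element.

Traverse the arcs bounding the collar in the order in which the nearby orbits follow them, and parametrize this circuit by $d\theta=|\tilde\nabla H|\,d\tilde\ell$. Extend $\theta$ into the collar by keeping it constant on the flow lines of $\tilde\nabla H$. A flow line that ends at a saddle receives the value of $\theta$ at that corner of the circuit.

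Near a saddle the collar occupies one or two quadrants of the chart. The function $(x_1^2-x_2^2)/2$ is constant on the flow lines, and along the axes its differential has length $|\tilde\nabla H|$. Hence, in each of these quadrants,

$$h=|x_1x_2|,\qquad \theta=\mathrm{const}\pm\tfrac12(x_1^2-x_2^2).$$

This is a conformal map of the quadrant onto a half-plane. Away from the saddles, $(h,\theta)$ are flow-box coordinates, smooth and nondegenerate up to the arcs. For small $h_0$ we therefore obtain a diffeomorphism from the collar onto a cylinder. We rescale $\theta$ to have period $2\pi$.

The explicit formula near the saddles, compactness elsewhere, and the equivalence of the two metrics give

$$|\nabla\theta|\le C|\nabla H|,\qquad |v\theta|\ge c|\nabla H|^2 .$$

The Jacobian of $(h,\theta)$ with respect to $dx$ is $|v\theta|$. Both singular values of the differential of $(h,\theta)$ are therefore comparable to $|\nabla H|$. This proves the equivalence of the Dirichlet integrals and the bound $dh\,d\theta\le C\,dx$. On the arcs, $d\theta=|v\theta|\,dt\asymp d\mu$. Finally,

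$$(vw)\,dx=dH\wedge dw=\pm\,\partial_\theta w\;dh\wedge d\theta,$$

which is the remaining identity. ∎
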